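\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=29mm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sop}{\operatorname{S}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fii}{\mathfrak i}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
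\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\slR}{\mathfrak{sl}(2,\RR)}
\newcommand{\eps}{\varepsilon}

\title{Semisimple Ideals, Radicals\\ and Negative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a real semisimple Lie algebra is an ideal of some Lie
algebra with a negative Ricci inner product exactly when the Cartan
decomposition of each simple factor satisfies $\dim\fk<3\dim\fp$.
In particular, $\mathrm{SO}(n,1)$ has no left-invariant metric of
negative Ricci curvature for $n\geq7$, and a stable radical direction
does not guarantee such a metric even in the absence of compact
ideals. It does guarantee one, for every Levi algebra, when the Levi
action on the nilradical is faithful. We then replace stability by a
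system of linear inequalities which is necessary for every
nonsemisimple Lie algebra and sufficient when the Levi algebra is
zero or split. This proves the cone and rank-one conjectures of
Nikolayevsky and Nikonorov. We also construct negative Ricci metrics
on all quasi-split simple groups of real rank at least two and on
$\mathrm{SL}(2,\RR)\times\mathrm{SL}(2,\RR)$.
\end{abstract}

\section{Introduction}

Suppose that an element of the radical of a Lie algebra expands the
nilradical. Is a compact semisimple ideal then the only obstruction to
negative Ricci curvature? The recent paper \cite{S} gives a positive
answer for a restricted class of Levi algebras and leaves general
noncompact Levi factors open. We show that the general answer is
negative and determine exactly which semisimple ideals are
obstructions. We also show that a Levi factor acting faithfully is
never an obstruction, and we find the optimal replacement for the
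hypothesis on the radical.

All Lie algebras are real and finite dimensional. We call one
\emph{Ricci negative} if it has an inner product with negative definite
Ricci tensor. We write $\fg=\fb\ltimes\fr$ for a Levi decomposition and
$\fn$ for the nilradical. As in \cite{S}, an element $Y\in\fr$ is a
\emph{stable direction} if the eigenvalues of $\ad Y|_\fn$ have positive
real parts. Theorem~1.1 of \cite{S} assumes a stable direction and
$\fb=\mathfrak u\oplus\fl\oplus\slR^{\oplus k}$, with $\mathfrak u$
compact and $\fl$ zero or Ricci negative. It states that $\fg$ is then
Ricci negative if and only if $\mathfrak u$ acts faithfully on $\fn$.

\subsection*{Semisimple ideals}

A compact semisimple ideal excludes negative Ricci curvature
\cite[Lemma~1.6]{JP}. Among noncompact simple algebras, nonexistence
was known only for $\slR$ \cite{Milnor}, \cite[Section~2.2]{Survey},
and that algebra does occur as an ideal of Ricci negative algebras
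\cite[Theorem~3.1]{S}.

\begin{theorem}[Ideal criterion]\label{thm:ideal}
For a semisimple Lie algebra $\fs\neq0$, the following are equivalent.
\begin{enumerate}
\item The Cartan decomposition $\fk\oplus\fp$ of every simple ideal of
$\fs$ satisfies $\dim\fk<3\dim\fp$.
\item $\fs$ is an ideal of a Ricci negative Lie algebra.
\item $\fs\oplus\fr$ is Ricci negative for some solvable $\fr$ with a
stable direction.
\end{enumerate}
\end{theorem}

By Cartan's classification, the noncompact simple algebras excluded by
this theorem are
\[
\begin{array}{ll}
\mathfrak{so}(p,q)&\text{with } p^2+q^2-p-q\geq6pq,\\
\mathfrak{su}(p,q)&\text{with } p^2+q^2-1\geq6pq,\\
\mathfrak{sp}(p,q)&\text{with } 2p^2+2q^2+p+q\geq12pq.
\end{array}
\]
They include $\mathfrak{so}(n,1)$ for $n\geq7$, and $\mathfrak{su}(n,1)$
and $\mathfrak{sp}(n,1)$ for $n\geq6$. Thus
$\mathfrak{so}(7,1)\oplus\mathfrak{aff}(\RR)$ has a stable direction and
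no compact ideal, but is not Ricci negative. The constructions of
\cite{DL,DLM} are sometimes summarized as covering most noncompact
simple groups. They concern complex and split groups, for which
$\dim\fk\leq\dim\fp$.

\subsection*{Radical directions and Levi actions}

By a \emph{filtration} of $\fn$ we mean a family
$F_s=\operatorname{span}\{e_i:\lambda_i\geq s\}$, $s\geq0$, defined by a
basis $(e_i)$ and weights $\lambda_i\geq0$, not all zero, such that
$[F_s,F_t]\subseteq F_{s+t}$. For an operator $T$ preserving each $F_s$,
put
\[
 \deg_FT=\int_0^\infty\tr(T|_{F_s})\,ds .
\]
We call $Y\in\fr$ an \emph{admissible direction} if $\tr\ad Y|_\fn>0$
and $\deg_F(\ad Y|_\fn)>0$ for every filtration preserved by $\ad Y$.
Stable directions are admissible, and the converse holds when $\fn$ is
abelian.

\begin{theorem}[Radical criterion]\label{thm:radical}
Let $\fg=\fb\ltimes\fr$ with $\fr\neq0$. If $\fg$ is Ricci negative, then
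$\fr$ contains an admissible direction. Conversely, suppose that
\[
 \fb=\fb_1\oplus\fl\oplus\slR^{\oplus k},\qquad k\geq0,
\]
where $\fb_1$ is any semisimple algebra acting faithfully on $\fn$ and
$\fl$ is Ricci negative. Either summand may be zero. Then $\fg$ is Ricci
negative in each of the following cases:
\begin{enumerate}
\item $\fr$ contains a stable direction;
\item $\fr$ contains an admissible direction and $\fb_1$ is zero or
quasi-split.
\end{enumerate}
\end{theorem}

The existence part of \cite[Theorem~1.1]{S} is case~1 with $\fb_1$
compact. Earlier instances of case~1 are in \cite{WillII,LW}, and its
solvable case is \cite[Theorem~2]{NN}.

Nikolayevsky and Nikonorov settled the solvable problem for abelian,
Heisenberg and standard filiform nilradicals \cite{NN}, and
Nikolayevsky did so for all filiform ones \cite{Nik}. Der\'e and Lauret
used the moment map to characterize the Ricci negative rank-one
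extensions in which the derivation is symmetric \cite{DeL}; see also
\cite{Gut}. Parts~1 and~2 below are the two conjectures from \cite{NN},
in the form given in \cite[Section~2.3]{Survey}. Part~3 answers the
reverse inheritance question of \cite[Section~8]{S}.

\begin{corollary}\label{cor:solvable}
Let $\fn\neq0$ be nilpotent and let $\ft(\fn)$ be a maximal abelian
algebra of real-diagonalizable derivations of $\fn$.
\begin{enumerate}
\item There is an open convex cone $\mathcal C\subseteq\ft(\fn)$ such
that a solvable algebra $\fr$ with nilradical $\fn$ is Ricci negative if
and only if, for some $Y\in\fr$, the real semisimple part of
$\ad Y|_\fn$ is conjugate into $\mathcal C$ under
$\operatorname{Aut}(\fn)$.
\item Such an $\fr$ is Ricci negative if and only if some subalgebra
$\RR Y+\fn$ is.
\item The radical of a Ricci negative Lie algebra is zero or Ricci
negative.
\end{enumerate}
\end{corollary}

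\subsection*{Quasi-split algebras}

Lauret and Will list eleven simple groups left undecided by \cite{DLM}
\cite[(1.1)]{LW}. The next theorem settles all of them except
$\mathrm{SL}(2,\CC)$. These ten are $\mathrm{SL}(3,\CC)$,
$\mathrm{SO}(5,\CC)$, $\mathrm{SO}(7,\CC)$, $\mathrm{Sp}(n,\CC)$ for
$n=3,4,5$, $\mathrm{Sp}(n,\RR)$ for $n=2,3$, and the complex and split
forms of $G_2$.

\begin{theorem}\label{thm:quasisplit}
Every quasi-split simple Lie algebra of real rank at least two is Ricci
negative. So is $\slR\oplus\slR$.
\end{theorem}

Hence the least dimension of a Ricci negative semisimple algebra with a
factor that is not Ricci negative is six. The example in \cite{S} has
dimension eleven. Together, the last two theorems give a classification
which covers, in particular, every Lie algebra with split Levi algebra.

\begin{corollary}\label{cor:classification}
Suppose that the Levi algebra of $\fg\neq0$ is zero or quasi-split, and
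that no ideal of $\fg$ is isomorphic to $\mathfrak{sl}(2,\CC)$ or
$\mathfrak{su}(2,1)$. Then $\fg$ is Ricci negative if and only if either
$\fr$ contains an admissible direction, or $\fr=0$ and
$\fg\not\cong\slR$.
\end{corollary}

\section{Ricci formulas and Cartan metrics}

Let $B$ be the Killing form of a metric Lie algebra and $\xi$ its
mean-curvature vector, so that $\langle\xi,x\rangle=\tr\ad x$. Put
$\Sop(T)=(T+T^*)/2$. Operators carry the Hilbert--Schmidt norm, and
symmetric forms are identified with self-adjoint operators. In an
orthonormal basis $(e_i)$ one has \cite[Section~2.1]{NN}
\begin{align}
 \Ric(x,x)&=\tfrac14\sum_{i,j}\langle[e_i,e_j],x\rangle^2
   -\|\Sop(\ad x)\|^2-\langle[\xi,x],x\rangle\label{eq:ric}\\
 &=M(x,x)-\tfrac12B(x,x)-\langle[\xi,x],x\rangle,\notag
\end{align}
where $M(x,x)=\frac14\sum\langle[e_i,e_j],x\rangle^2-\frac12\|\ad x\|^2$.

Let $\fii$ be an ideal, $(f_a)$ an orthonormal basis of $\fii^\perp$,
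and $T_a=\ad f_a|_\fii$. Splitting the sums in \eqref{eq:ric} gives
\begin{equation}\label{eq:ideal}
 \Ric|_\fii=M_\fii-\tfrac12B_\fii+\tfrac12\sum_a[T_a,T_a^*]
 +\tfrac14\sum_{a,b}\langle[f_a,f_b],\cdot\rangle^2-\Sop(\ad\xi|_\fii).
\end{equation}
If $\fii$ is unimodular and $\mathfrak m=\fii^\perp$ is a subalgebra
acting on it by $\rho$, then $\xi\in\mathfrak m$, and for
$X\in\mathfrak m$, $v\in\fii$,
\begin{equation}\label{eq:semidirect}
\begin{aligned}
 \Ric(X,X)&=(M_{\mathfrak m}-\tfrac12B_{\mathfrak m})(X,X)
   -\langle[\xi,X],X\rangle-\|\Sop(\rho(X))\|^2,\\
 \Ric(X,v)&=-\tr\bigl(\Sop(\rho(X))\Sop(\ad v|_\fii)\bigr).
\end{aligned}
\end{equation}
For symmetric $A,E$ and $A_\eps=e^{\eps E}Ae^{-\eps E}$ we shall use
\begin{equation}\label{eq:linearization}
 \tfrac12[A_\eps,A_\eps^*]=\eps[A,[A,E]]+O(\eps^2).
\end{equation}

For a bracket $\mu$ on a Euclidean space write
$h\cdot\mu=h\mu(h^{-1}\cdot,h^{-1}\cdot)$, let $E\cdot\mu$ be the
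infinitesimal action, and put $|\mu|^2=\sum(\mu_{ij}^k)^2$. Then
$\tr(EM_\mu)=\frac14\langle E\cdot\mu,\mu\rangle$. For
$\Lambda=\operatorname{diag}(\lambda_i)$, and for a derivation $T$ of
$\mu$, this gives
\begin{equation}\label{eq:moment}
 \tr(\Lambda M_\mu)=\tfrac14\sum(\mu_{ij}^k)^2(\lambda_k-\lambda_i-\lambda_j),
 \qquad
 \tr(M_\mu[T,E])=\tfrac14\langle E\cdot\mu,T^*\cdot\mu\rangle .
\end{equation}
In particular $\tr(M_\mu[T,T^*])\geq0$, and $M_\mu$ commutes with $T$
whenever $T^*$ is also a derivation.

We say that $\fg$ \emph{degenerates} to $\fg'$ if the bracket of $\fg'$
is a limit of brackets isomorphic to that of $\fg$. If $\fg'$ is Ricci
negative, then so is $\fg$, by continuity \cite[Proposition~1]{NN}. We
also use one result from \cite[Theorem~3.1]{S}:
\begin{equation}\label{eq:attach}
 \text{if $\fg\neq0$ is Ricci negative, then so is $\slR\oplus\fg$.}
\end{equation}

For a semisimple algebra with Cartan involution $\theta$, put
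$Q=-B(\cdot,\theta\cdot)$. The $Q$-transpose of $\ad X$ is
$(\ad X)^t=-\ad\theta X$, so $\|\ad X\|_Q^2=Q(X,X)$. Let
$\fk\oplus\fd\oplus\fn^+$ be an Iwasawa decomposition and
$\fh=\ft\oplus\fd$, $\ft\subseteq\fk$, a Cartan subalgebra. The algebra
is \emph{quasi-split} if $\ft$ is the whole centralizer of $\fd$ in
$\fk$. Let $V$ be the $Q$-orthogonal complement of $\fh$. Choose
$Q$-orthonormal bases $(H_b)$ of $\fh$, adapted to $\ft\oplus\fd$, and
$(v_j)$ of $V$, and put
\[
 s(v)=\sum_b|[H_b,v]|_Q^2,\qquad m(v)=\sum_j|[v,v_j]_V|_Q^2
 \qquad(v\in V).
\]
The form $s$ is positive definite because $\fh$ is its own centralizer.

\begin{lemma}\label{lem:cartan}
For $Q_\eps=\eps Q|_\fh\oplus Q|_V$, $H\in\fh$ and $v\in V$, one has
$\Ric(H,v)=0$ and
\[
 \Ric(H,H)=\tfrac{\eps^2}4Q(H,H)-Q(H_\fp,H_\fp),\qquad
 \Ric(v,v)=-\tfrac14m(v)-\tfrac\eps2s(v)-\tfrac12B(v,v).
\]
The Ricci operator of $Q$ itself is $-\frac14I+\frac12\theta$.
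\end{lemma}
\begin{proof}
Over a $Q$-orthonormal basis of the whole algebra,
$\sum Q([X_i,X_j],x)^2=Q(x,x)$. Only pairs from $V$ have brackets with
an $\fh$-component. Hence the first sum of \eqref{eq:ric} is
$\frac{\eps^2}4Q(H,H)$ at $(H,H)$ and $\frac\eps4Q(H,v)=0$ at $(H,v)$.
Also $\Sop(\ad H)=\ad H_\fp$ and $B(H_\fp,v)=0$. This proves the formulas
involving $H$.

Both off-diagonal blocks of $\ad v$ have squared $Q$-norm $s(v)$. Thus
$m(v)=Q(v,v)-2s(v)$ and $\|\ad v\|^2=m(v)+(\eps+\eps^{-1})s(v)$. In the
first sum of \eqref{eq:ric}, mixed pairs contribute
$\frac14\cdot2\eps^{-1}s(v)$, and pairs from $V$ contribute
$\frac14(Q(v,v)-2s(v))$. So $M(v,v)=-\frac14m(v)-\frac\eps2s(v)$. The
last assertion is the case $\eps=1$.
\end{proof}

\section{Proof of the ideal criterion}

\subsection{A trace inequality}

The implication $2\Rightarrow1$ of Theorem~\ref{thm:ideal} follows by
applying the next result to each simple ideal. The implication
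$3\Rightarrow2$ is trivial.

\begin{theorem}\label{thm:trace}
Let $\fs$ be a semisimple ideal of a metric Lie algebra. There is a
Cartan involution of $\fs$ such that, for a $Q$-orthonormal basis $(X_i)$
of $\fs$,
\[
 \sum_i\Ric(X_i,X_i)\geq\tfrac14(\dim\fk-3\dim\fp).
\]
\end{theorem}

By Lemma~\ref{lem:cartan}, equality holds for the metric $Q$ on $\fs$.
The proof needs two lemmas. In the first, $\theta$ is arbitrary and
$[X_i,X_j]=\sum_kc_{ij}^kX_k$. For an operator $C$ define $Z_C\in\fs$ by
$Q(Z_C,Z)=\tr(C\ad Z)$.

\begin{lemma}\label{lem:casimir}
If $A=\operatorname{diag}(\alpha_i)$ and $C=\operatorname{diag}(\gamma_i)$
in the basis $(X_i)$, then
\[
 \sum_{i,j,k}(c_{ij}^k)^2\alpha_i(\gamma_k-\gamma_j)=Q(Z_A,Z_C).
\]
\end{lemma}
\begin{proof}
The basis $X^j=-\theta X_j$ is $B$-dual to $(X_j)$, and
$(\ad X_j)^t=\ad X^j$. The left side is therefore $\tr(A\mathcal L)$,
where
\[
 \mathcal LX=\sum_j\bigl[X^j,\,C[X_j,X]-[CX_j,X]\bigr].
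\]
Invariance of the Casimir tensor gives
$\sum X^j\otimes[X_j,X]=\sum[X,X^j]\otimes X_j$. By the Jacobi identity,
\[
 \mathcal LX=\sum_j\bigl([[X,X^j],CX_j]+[X^j,[X,CX_j]]\bigr)
 =\Bigl[\sum_j[CX_j,X^j],\,X\Bigr].
\]
Finally $\sum Q([CX_j,X^j],Z)=\sum Q(CX_j,[Z,X_j])=\tr(C\ad Z)$. So
$\mathcal L=\ad Z_C$, and $\tr(A\mathcal L)=Q(Z_A,Z_C)$.
\end{proof}

\begin{lemma}\label{lem:scalar}
For $a,b,c>0$,
\[
 \frac{(a+b-c)^2}{ab}\geq1+2\log\frac{(a+b)^2}{(a+c)(b+c)} .
\]
\end{lemma}
\begin{proof}
Normalize $a+b=2$ and put $m=ab\in(0,1]$. The difference of the two
sides and its derivative are
\[
 f(c)=\frac{(2-c)^2}m-1+2\log\frac{m+2c+c^2}4,\qquad
 f'(c)=\frac{2c(c^2-4+3m)}{m(m+2c+c^2)}.
\]
The minimum is attained at $z=\sqrt{4-3m}\geq1$. Its value is
\[
 \psi(z)=\frac{3(2-z)}{2+z}-1+2\log\frac{(z+1)(z+2)}6 .
\]
Now $\psi(1)=0$, and $\psi'(z)\geq-12/(z+2)^2+4/(z+2)\geq0$ for $z\geq1$.
\end{proof}

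\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Write the given metric on $\fs$ as $Q(\Phi\,\cdot,\cdot)$. The group
$\operatorname{Int}(\fs)$ is closed in $\operatorname{End}(\fs)$, so
$a\mapsto\sum\langle aX_i,aX_i\rangle$ attains a minimum on it. After
conjugating $\theta$ we may assume that this happens at $a=I$. Then
\begin{equation}\label{eq:critical}
 \tr(\Phi\ad Z)=0\quad\text{for all }Z\in\fs,
 \qquad\text{that is, } Z_\Phi=0 .
\end{equation}
Choose the $X_i$ to be eigenvectors of $\Phi$, with eigenvalues $x_i>0$.

We first bound the last three terms of \eqref{eq:ideal}. Every
derivation of $\fs$ is inner, so the term containing $\xi$ has zero
$Q$-trace by \eqref{eq:critical}. The term containing $[f_a,f_b]$ is
nonnegative. If $T$ is a derivation with $TX_i=\sum_kt_{ki}X_k$, then
\[
 \sum_i\langle[T,T^*]X_i,X_i\rangle
 =\sum_{i,k}t_{ki}^2\,\frac{x_k(x_k-x_i)}{x_i}
 \geq\sum_{i,k}t_{ki}^2(x_k-x_i)=\tr(\Phi[T,T^t])=0,
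\]
because $[T,T^t]$ is again a derivation. Thus $\sum\Ric(X_i,X_i)$ is at
least the $Q$-trace of $M_\fs-\frac12B_\fs$, which equals
\begin{equation}\label{eq:qtrace}
 \frac14\sum(c_{ij}^k)^2\Bigl(\frac{x_k^2}{x_ix_j}-\frac{x_k}{x_i}
 -\frac{x_k}{x_j}\Bigr)+\frac12(\dim\fk-\dim\fp).
\end{equation}
We have $\sum(c_{ij}^k)^2=\dim\fs$. Lemma~\ref{lem:casimir} with
$A=\Phi^{-1}$ and $C=\Phi$ gives $\sum(c_{ij}^k)^2(x_k-x_j)/x_i=0$, and
the same holds with $i,j$ interchanged. Subtracting a quarter of these
two sums from \eqref{eq:qtrace} turns it into
\[
 \tfrac14W-\dim\fp,\qquad
 W=\sum(c_{ij}^k)^2\,\frac{(x_i+x_j-x_k)^2}{x_ix_j}.
\]
Lemma~\ref{lem:scalar}, the identity
$\log(u/v)=\int_0^\infty(e^{-rv}-e^{-ru})\,dr/r$, and
Lemma~\ref{lem:casimir} with $A=C=e^{-r\Phi}$ give
\[
 W-\dim\fs\geq4\sum(c_{ij}^k)^2\log\frac{x_i+x_j}{x_i+x_k}
 =4\int_0^\infty|Z_{e^{-r\Phi}}|_Q^2\,\frac{dr}r\geq0 .
\]
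Hence \eqref{eq:qtrace} is at least $\frac14\dim\fs-\dim\fp$, as claimed.
\end{proof}

\subsection{Sharpness}

We prove $1\Rightarrow3$. By taking orthogonal direct sums we may assume
that $\fs$ is simple. Put $d=\dim\fs$ and
$\gamma=(3\dim\fp-\dim\fk)/(4d)>0$. For a $Q$-orthonormal basis $(P_a)$
of $\fp$, consider
\[
 L(E)=\sum_a[\ad P_a,[\ad P_a,E]]
\]
on symmetric operators. This map is positive semidefinite. Its kernel
consists of the symmetric operators commuting with $\ad\fp$, hence with
$\ad\fs$, and these are scalars. By Lemma~\ref{lem:cartan} there is a
unique traceless $E$ with $\Ric_Q+L(E)=-\gamma I$. Uniqueness shows that
$E$ commutes with $\ad\fk$.

Let $\fe=\fd\oplus\fn^+$ and let $U$ be an abelian algebra on the vector
space $\fs^{\oplus n}$. Form
\[
 \fg=(\fe\oplus\RR Z)\ltimes_\rho(\fs\oplus U).
\]
Here $\fe$ acts on $\fs$ and on each copy in $U$ by the adjoint
representation, and $Z$ acts as $0$ on $\fs$ and as $I$ on $U$. The
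action on $\fs$ is inner, so $\fg\cong\fs\oplus\fr$ with
$\fr=(\fe\oplus\RR Z)\ltimes U$. The nilradical of $\fr$ is
$\fn^+\ltimes U$. If $A_0\in\fd$ lies in the open positive chamber, then
$A_0+tZ$ is stable for large $t$.

The projection $\fe\to\fp$ is bijective. Give $\fe$ the reference metric
$Q(X_\fp,X_\fp)$, with orthonormal basis $e_a=K_a+P_a$, $K_a\in\fk$,
and mean-curvature vector $\xi_0$. For $X\in\fe$,
\[
 \tr\ad_\fe X=\sum_aQ([X_\fp,K_a],P_a)=Q\Bigl(\sum_a[K_a,P_a],X_\fp\Bigr),
\]
so $(\xi_0)_\fp=\sum[K_a,P_a]$. Consequently, for any representation
$\pi$ of $\fs$ in which $\fk$ acts by skew operators,
\begin{equation}\label{eq:harmonic}
 \tfrac12\sum_a[\pi(e_a),\pi(e_a)^*]-\Sop(\pi(\xi_0))
 =\tfrac12\sum_a[\pi(P_a),\pi(P_a)^*].
\end{equation}

Make the four summands of $\fg$ orthogonal. Use $\eps$ times the
reference metric on $\fe$, put $|Z|=1$, use
$Q(e^{\eps E}\cdot,e^{\eps E}\cdot)$ on $\fs$, and use $Q$ on each copy
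in $U$. Then $\xi=\eps^{-1}\xi_0+ndZ$. By \eqref{eq:ideal},
\eqref{eq:harmonic} and \eqref{eq:linearization}, the Ricci block on $U$
is $-ndI$, and the block on $\fs$ tends to $\Ric_Q+L(E)=-\gamma I$ as
$\eps\to0$. The bilinear form $\Ric_\fe$ does not depend on $\eps$. By
\eqref{eq:semidirect}, the Ricci form at $X+zZ+v+u$, with $v\in\fs$ and
$u\in U$, therefore tends to
\[
 \Ric_\fe(X,X)-(n+1)|X_\fp|_Q^2-2Q(X_\fp,v)-\gamma|v|_Q^2-nd(z^2+|u|^2).
\]
This is negative definite for large $n$. Fixing such an $n$ and then a
small $\eps$ completes the proof of Theorem~\ref{thm:ideal}.\qed

\section{Admissible directions and a normal form}

Let $\fg=\fb\ltimes\fr$ with $\fr\neq0$, and recall that
$[\fg,\fr]\subseteq\fn$. By complete reducibility, the centralizer of
$\fb$ in $\fr$ maps onto $\fr/\fn$. So does a Cartan subalgebra $\fc$ of
that centralizer, since $\fr/\fn$ is abelian. Choose a subspace
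$\fa\subseteq\fc$ with $\fr=\fa\oplus\fn$. Note that an ideal of $\fb$
acting trivially on $\fn$ commutes with $\fr$, and so is a direct
summand of $\fg$.

Decompose $\fn_\CC$ into generalized weight spaces $\fn_\chi$ for the
nilpotent algebra $\fc$. For $A\in\fa$, let $D_A$ and $R_A$ act on
$\fn_\chi$ by $\chi(A)$ and $\operatorname{Re}\chi(A)$. These are real
derivations of $\fn$, linear in $A$, and they commute with each other
and with $\ad(\fb+\fc)|_\fn$. The derivations $N_A=\ad A|_\fn-D_A$ are
simultaneously strictly triangular. If $D_A=0$, then $\ad A$ is
nilpotent on $\fr$, so $A\in\fn$ and $A=0$.

\subsection{Necessity}

Given an inner product on $\fn$, a filtration has an orthonormal adapted
basis. It thus corresponds to a nonzero symmetric operator
$\Lambda=\operatorname{diag}(\lambda_i)\geq0$ such that $\mu_{ij}^k=0$
whenever $\lambda_k<\lambda_i+\lambda_j$, where $\mu$ is the bracket of
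$\fn$. An operator $T$ preserves it exactly when $T_{ki}=0$ for
$\lambda_k<\lambda_i$, and then $\deg_FT=\tr(\Lambda T)$. By compactness
of the orthogonal group, these are closed conditions on $\Lambda$. Every
$F_s$ is an ideal of $\fn$, since $F_0=\fn$.

The next proof adapts Kempf's uniqueness argument for optimal
destabilizing subgroups \cite{Kempf}.

\begin{lemma}\label{lem:kempf}
Let $R$ be a real-diagonalizable derivation of $\fn$ and $\mathcal T$ a
set of derivations commuting with $R$. Suppose that $\deg_FR>0$ for all
filtrations preserved by $R$ and $\mathcal T$. Then there is $\eps>0$
such that $\deg_F(R-\eps I)>0$ for all filtrations preserved by $R$.
\end{lemma}
\begin{proof}
By compactness there is $\eps>0$ with $\deg_F(R-2\eps I)\geq0$ for the
filtrations preserved by $R$ and $\mathcal T$. Suppose that this fails
for some filtration preserved by $R$. On the set of such filtrations,
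the function $\deg_F(R-2\eps I)+\sum\lambda_i^2$ then attains a negative
minimum. Any two of them have a common adapted basis of eigenvectors of
$R$. In this basis the bracket condition is a system of linear
inequalities on the weights, and the function is strictly convex in the
weights. Hence the minimizer is unique. It is therefore fixed by $e^{tT}$
for $T\in\mathcal T$, which contradicts the choice of $\eps$.
\end{proof}

\begin{lemma}\label{lem:necessity}
If $\fg$ is Ricci negative, or if $\fr$ contains an admissible direction,
then there are $Y\in\fa$ and $\eps>0$ such that
\begin{equation}\label{eq:strong}
 \tr R_Y>0,\qquad \deg_F(R_Y-\eps I)>0
 \quad\text{for all filtrations preserved by }R_Y .
\end{equation}
This $Y$ is admissible. If $\fr$ contains a stable direction, $Y$ can be
taken stable.
\end{lemma}
\begin{proof}
Suppose that $\Ric<0$, and let $\Lambda$ describe a filtration by ideals
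of $\fg$. Pair \eqref{eq:ideal} for $\fii=\fn$ with $\Lambda$. We have
$B_\fn=0$ and $\tr(\Lambda M_\mu)\geq0$ by \eqref{eq:moment}. For $T$
preserving the filtration,
$\tr(\Lambda[T,T^*])=\sum T_{ki}^2(\lambda_k-\lambda_i)\geq0$. Hence
\[
 0>\tr(\Lambda\Ric|_\fn)\geq-\deg_F(\ad\xi|_\fn).
\]
Weight one on the center of $\fn$ and weight zero on a complement define
such a filtration. So $\xi\neq0$, and
$\tr\ad\xi|_\fn=\tr\ad\xi=|\xi|^2>0$.

Let $Y$ be the $\fa$-component of $\xi$ in $\fb\oplus\fa\oplus\fn$ or, in
the second case, of the admissible direction. Elements of $\fb+\fn$ have
trace zero on each ideal of $\fg$ contained in $\fn$. The operator $R_Y$
is a polynomial in $\ad Y|_\fn$, and the two have equal traces on every
$\ad Y$-invariant subspace. Lemma~\ref{lem:kempf} with
$\mathcal T=\ad(\fb+\fc)|_\fn$ now gives \eqref{eq:strong}, and
\eqref{eq:strong} shows that $Y$ is admissible. Adding an element of
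$\fn$ to a direction does not change its eigenvalues on the quotients of
the lower central series of $\fn$, which proves the last assertion.
\end{proof}

This proves the necessity part of Theorem~\ref{thm:radical}.

\subsection{Removing the nilpotent parts}

For a stable direction one can contract the bracket of $\fn$ to zero
\cite{NN}, \cite[Lemma~4.1]{S}. In general it must be kept under control
while the $N_A$ are removed. We do this with a penalized functional of
Kempf--Ness type \cite{KN}. Fix a Cartan involution of $\fb$.

\begin{proposition}\label{prop:normal}
Assume \eqref{eq:strong}. Then $\fg$ degenerates to
$(\fb\oplus\fa)\ltimes_\rho(\fn,\mu')$, where $\fa$ is abelian, $\mu'$ is
nilpotent and $\rho(X+A)=\ad X|_\fn+D_A$. There is an inner product on
$\fn$ for which $\rho(\fk)$ and the $D_A-R_A$ are skew, $\rho(\fp)$ and
the $R_A$ are symmetric, and $M_{\mu'}<R_Y$.
\end{proposition}
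\begin{proof}
Take a Hermitian product on $\fn_\CC$ which is invariant under
$\fk+i\fp$ and makes the $\fn_\chi$ orthogonal. Its real part on $\fn$
has the stated symmetry properties. Let $\mathcal R$ be the set of all
the skew and symmetric derivations just listed, and let $\mathcal Z$ be
its centralizer in $\mathrm{GL}(\fn)$. This group is closed under
adjoints and polar decomposition. Put $R=R_Y-\eps I$ and
\[
 \Psi(h)=\tfrac18|h\cdot\mu|^2-\sum_{d\in\operatorname{Spec}R}
 d\,\log\bigl|\det h|_{\ker(R-dI)}\bigr|\qquad(h\in\mathcal Z).
\]
For symmetric $E$ commuting with $\mathcal R$, the function
$s\mapsto\Psi(e^{sE}h)$ is convex, with derivative
$\tr(E(M_{h\cdot\mu}-R))$ at $s=0$. Let
\[
 \varphi(u)=\bigl(u+\sqrt{1+u^2}\bigr)^2 .
\]
Then $\varphi,\varphi'>0$, $\varphi(u)\geq u^2$ for $u\geq0$, and
$\varphi''(u)\geq c(1+|u|)^{-4}$. Here and below, $c$ and $C$ denote
positive constants independent of the parameter $t$. For
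$b\in\mathcal Z$, write $hb^{-1}=e^Uk$ with $U$ symmetric and $k$
orthogonal, and set $f_b(h)=\Psi(h)+\tr\varphi(U)$. The last term has
derivative $\tr(E\varphi'(U))$ along $e^{sE}h$. The operators
$M_{h\cdot\mu}$, $R$ and $U$ all commute with $\mathcal R$, the first by
\eqref{eq:moment}. So a minimizer of $f_b$ satisfies
\begin{equation}\label{eq:EL}
 M_{h\cdot\mu}=R-\varphi'(U).
\end{equation}

\emph{Step 1: a first minimizer.} For symmetric $\Lambda\neq0$ commuting
with $\mathcal R$,
\[
 f_I(e^{-s\Lambda})=\tfrac18\sum(\mu_{ij}^k)^2
 e^{2s(\lambda_i+\lambda_j-\lambda_k)}+s\tr(\Lambda R)+\tr\varphi(-s\Lambda).
\]
This is convex in $s$ and tends to $+\infty$. Indeed, if $\Lambda$ has a
negative eigenvalue, the last term grows quadratically. If $\Lambda\geq0$
does not define a filtration, the first term grows exponentially.
Otherwise $\tr(\Lambda R)>0$ by \eqref{eq:strong}. By convexity on rays
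and compactness of the unit sphere, $f_I$ has a minimizer. Pull the inner
product back by it. The symmetry properties persist, and now
$M_\mu=R-P$ with $P>0$. Convexity of $\Psi$ gives
\begin{equation}\label{eq:lower}
 \Psi(ke^E)\geq\Psi(I)-\tr(PE)
 \geq\Psi(I)+\sum_i\bigl(c\,(\epsilon_i)_--C(\epsilon_i)_+\bigr),
\end{equation}
where the $\epsilon_i$ are the eigenvalues of $E$.

\emph{Step 2: moving the base point.} Put $W_1=\fn$ and
$W_{j+1}=\sum_AN_AW_j$. These subspaces are $\mathcal R$-invariant and
decrease to zero. Let $b_t\in\mathcal Z$ act as $e^{-jt}$ on
$W_j\cap W_{j+1}^\perp$. Then $\|b_t\|\leq Ce^{-t}$ and, for fixed $A$,
$\|b_tN_Ab_t^{-1}\|\leq Ce^{-t}$. The eigenvalues $u_i$ of $U$ differ by
at most $Ct$ from the logarithms of the singular values of $h$. So
\eqref{eq:lower} and the growth of $\varphi$ give
\[
 f_{b_t}(h)\geq c\sum|u_i|-C(1+t),\qquad f_{b_t}(I)\leq C(1+t)^2 .
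\]
Thus $f_{b_t}$ has a minimizer $h_t$, and there $|u_i|\leq C(1+t)^2$. Put
$\mu_t=h_t\cdot\mu$. Let $\Lambda$ act as $2j-1$ on the orthogonal
complement of the $(j+1)$st term of the lower central series of $\mu_t$
in the $j$th term. By \eqref{eq:moment} and \eqref{eq:EL},
\[
 \tfrac14|\mu_t|^2\leq\tr(\Lambda M_{\mu_t})\leq\tr(\Lambda R)\leq C .
\]
Hence $\varphi'(U)$ is bounded, so $u_i\leq C$ and $h_t\to0$.

\emph{Step 3: the limit.} The operator $N=h_tN_Ah_t^{-1}$ is a derivation
of $\mu_t$ commuting with $R$. By \eqref{eq:moment} and \eqref{eq:EL}, in
an eigenbasis of $U$,
\[
 \sum_{i,j}N_{ij}^2\bigl(\varphi'(u_i)-\varphi'(u_j)\bigr)
 =\tr(\varphi'(U)[N,N^*])\leq0 .
\]
Since $h_t=e^Ukb_t$, we have $|N_{ij}|\leq Ce^{u_i-u_j}e^{-t}$. The
entries with $u_i\leq u_j+1$ are therefore $O(e^{-t})$, and the negative
terms of the sum are $O(e^{-2t})$. So each positive term is $O(e^{-2t})$
too. If $u_i>u_j+1$, then $\varphi'(u_i)-\varphi'(u_j)\geq c(1+t)^{-8}$.
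It follows that $N\to0$.

Transport the bracket of $\fg$ by the map which is the identity on
$\fb\oplus\fa$ and $h_t$ on $\fn$. The action of $\fb$ is unchanged, that
of $A$ tends to $D_A$, and $h_t[A,A']\to0$ for $A,A'\in\fa$. Along a
subsequence $\mu_t\to\mu'$, and $M_{\mu'}\leq R<R_Y$.
\end{proof}

\section{Proof of the radical criterion}

It remains to prove sufficiency. The factors $\slR$ acting trivially on
$\fn$ are direct summands, and they can be restored at the end by
\eqref{eq:attach}. The other factors $\slR$ can be included in $\fb_1$.
So assume that $\fb=\fb_1\oplus\fl$.

Take $Y$ from Lemma~\ref{lem:necessity} and put $\tau=\tr R_Y$. It is
enough to treat the algebra of Proposition~\ref{prop:normal}. In case~1
we have $R_Y>0$, and we degenerate further to $\mu'=0$ by rescaling
$\fn$. In case~2 we rescale $\mu'$ by $\sqrt\tau$. In both cases
$M_{\mu'}<\tau R_Y$. We use the notation $\fh,\ft,\fd,\fn^+$ for $\fb$,
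with a subscript $1$ for the parts lying in $\fb_1$.

\subsection{Two deformations of the nilradical metric}

The following deformations extend those of \cite[Lemma~2]{NN} and
\cite[Sections~4.2--4.3]{S}. Call the orthogonal complements of
successive terms of the lower central series of $\mu'$ the
\emph{layers}. They are preserved by $\rho$, because the adjoints of its
values are derivations. The operators $\rho(\fh\oplus\fa)$ are normal and
commute. So each layer is an orthogonal sum of lines and planes $E_j$ on
which these operators act as $aI$ or as $aI+bJ$, where $J$ is a rotation
through a right angle.

Let $p$ be the identity on the lines and
$\operatorname{diag}(1,1+\delta)$ on the planes. For $\delta>0$, the
operator $p(aI+bJ)p^{-1}$ is skew only if $a=b=0$. Moreover $\rho$ is
injective on $\fh_1\oplus\fa$. Indeed, $\rho(H+A)=0$ makes $\rho(H)$
commute with $\rho(\fb_1)$, so $H=0$ by faithfulness, and then $A=0$.
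Hence
\begin{equation}\label{eq:injective}
 \Sop\bigl(p\rho(H+A)p^{-1}\bigr)\neq0\qquad(0\neq H+A\in\fh_1\oplus\fa).
\end{equation}
Fix $\delta$ so small that $D=pD_Yp^{-1}$ satisfies
\begin{equation}\label{eq:nblock}
 M_{p\cdot\mu'}+\tfrac12[D,D^*]-\tau\Sop(D)<0 .
\end{equation}

Take $A_0\in\fd$ in the open positive chamber, and let $a_j$ be the
eigenvalue of $\rho(A_0)$ on $E_j$. In case~2 put $c_j=-a_j$. In case~1
choose distinct numbers $c_j$ with $c_i<c_j$ whenever $a_i>a_j$. Let
$q_t$ act as $e^{c_jt}$ on $E_j$. It commutes with $p$ and $D_Y$. It also
fixes $\mu'$, since $\mu'=0$ in case~1 and $q_t=e^{-t\rho(A_0)}$ in
case~2. Put $\rho_t=pq_t\rho(\cdot)q_t^{-1}p^{-1}$.

\begin{lemma}\label{lem:base}
There are an inner product on $\fb$ and a number $t$ such that
\[
 \Ric_\fb(X,X)<\|\Sop(\rho_t(X+A))\|^2\qquad(0\neq X+A\in\fb\oplus\fa).
\]
\end{lemma}
\begin{proof}
The block $E_j\to E_i$ of $\rho_t$ is $e^{(c_i-c_j)t}$ times that of
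$\rho_0$. Let $\bar\rho$ be the sum of the blocks with $c_i=c_j$. It is
independent of $t$, it satisfies
$\|\Sop(\bar\rho)\|\leq\|\Sop(\rho_t)\|$, and it vanishes on $\fn^+$.
Give $\fl$ a negative Ricci metric. By \eqref{eq:injective}, the form
\[
 \omega(H+X'+A)=\|\Sop(\bar\rho(H+X'+A))\|^2-\Ric_\fl(X',X')
\]
is positive definite on $\fh_1\oplus\fl\oplus\fa$. Choose $\eps>0$ so
that $\omega-\frac{\eps^2}4Q(H,H)$ is still positive definite. Give
$\fb_1$ the metric $Q_\eps$, orthogonal to $\fl$.

Suppose that the inequality fails for a sequence $t\to\infty$, at unit
vectors converging to $X+A$. Then
\begin{equation}\label{eq:contradiction}
 \Ric_\fb(X,X)\geq\|\Sop(\bar\rho(X+A))\|^2,
\end{equation}
and the symmetric parts stay bounded along the sequence. Boundedness
forces the blocks of $\rho(X)$ with $c_i>c_j$ to vanish. Elements of
$\fd\oplus\fn^+$ have this property, hence so does the Iwasawa component
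$K\in\fk$ of $X$. As $\rho(K)$ is skew, it has only blocks with
$c_i=c_j$. In case~1 it therefore preserves each $E_j$ and commutes with
$\rho(\fh)$. In case~2 it commutes with $\rho(A_0)$. The kernel of
$\rho|_\fb$ lies in $\fl$. So the $\fb_1$-component of $K$ centralizes
$\fh_1$ in case~1 and $\fd_1$ in case~2. In both cases it lies in
$\ft_1$, in case~2 because $\fb_1$ is quasi-split.

Thus $X=H+N+X'$ with $H\in\fh_1$, $N\in\fn_1^+$ and $X'\in\fl$. Since
$B(N,N)=0$, Lemma~\ref{lem:cartan} and \eqref{eq:contradiction} give
\[
 0\leq\tfrac{\eps^2}4Q(H,H)-\omega(H+X'+A)-\tfrac\eps2s(N).
\]
This forces $X+A=0$, a contradiction.
\end{proof}

\subsection{The full Ricci tensor}

Transport the bracket by $pq_t$, with $t$ as in Lemma~\ref{lem:base}. Let
$\fa_0=\{A\in\fa:\tr D_A=0\}$, and make $\fb$, $\fa_0$, $\RR Y$ and $\fn$
orthogonal. Put $|Y|=1$. Multiply the metric on $\fb$ and a fixed metric
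on $\fa_0$ by a constant $\kappa$. Then $\xi=\tau Y$.

By \eqref{eq:semidirect} and Lemma~\ref{lem:base}, the Ricci form on
$\fb\oplus\fa$ is negative definite for every $\kappa$. The mixed block
vanishes, because $\Sop(\rho_t(X+A))$ preserves the layers while
$\ad v|_\fn$ is strictly triangular with respect to them. By
\eqref{eq:ideal}, the block on $\fn$ is the left side of
\eqref{eq:nblock} plus $O(\kappa^{-1})$. It is negative for large
$\kappa$. This proves Theorem~\ref{thm:radical}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:solvable}]
With $\fb=0$, the theorem says that a nonzero solvable algebra is Ricci
negative exactly when it has an admissible direction. Admissibility of
$Y$ depends only on $\fn$ and $\ad Y|_\fn$, which gives parts~2 and~3.
For part~1, let $\mathcal C$ consist of those $R\in\ft(\fn)$ with
$\tr R>0$ and $\deg_FR>0$ for all filtrations preserved by $\ft(\fn)$.
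It is a convex cone, and it is open by compactness. Every
real-diagonalizable derivation is conjugate into $\ft(\fn)$, so
\eqref{eq:strong} gives necessity. Conversely, if the real semisimple
part of $\ad Y|_\fn$ is conjugate into $\mathcal C$, then $Y$ is
admissible by Lemma~\ref{lem:kempf} with $\mathcal T$ the corresponding
conjugate of $\ft(\fn)$.
\end{proof}

\section{Quasi-split semisimple algebras}

\subsection{An explicit metric in dimension six}

In $\slR\oplus\slR$ choose bases $H_i,K_i,P_i$ of the two ideals with
\[
 [H_i,K_i]=P_i,\qquad[H_i,P_i]=K_i,\qquad[K_i,P_i]=H_i .
\]
Declare these six vectors orthogonal except for the pair $H_1,H_2$, and
set
\[
 G=(\langle H_i,H_j\rangle)=\begin{pmatrix}4&2\\2&4\end{pmatrix},\qquad
 |K_i|^2=x=2,\qquad|P_i|^2=y=5 .
\]
Negating $K_i,P_i$ for one $i$, or negating $H_1,H_2,P_1,P_2$, gives an
isometric automorphism. So the only off-diagonal Ricci entry is
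$\Ric(H_1,H_2)$. With $a=(G^{-1})_{ii}=1/3$, formula \eqref{eq:ric} gives
\begin{align*}
 \Ric(K_i,K_i)&=\frac{a(x^2-y^2)+2y-G_{ii}}{2y}=-\frac1{10},\\
 \Ric(P_i,P_i)&=\frac{a(y^2-x^2)-2x-G_{ii}}{2x}=-\frac14,\\
 (\Ric(H_i,H_j))&=\frac{G^2-(x+y)^2I}{2xy}
  =\frac1{20}\begin{pmatrix}-29&16\\16&-29\end{pmatrix}.
\end{align*}
The Ricci tensor is negative definite.

\subsection{Simple algebras of higher real rank}

Let $\fs$ be quasi-split and simple, with $\dim\fd\geq2$. We shrink the
Cartan subalgebra, in the spirit of \cite{DL,DLM}, and cancel the Killing
form by a small change of metric on $V$. A tilt of the frame, similar to
that in \cite[Theorem~3.1]{S}, then makes $\ft$ negative.

Here $V$ is the sum of the restricted root spaces $\fs_\lambda$,
$\lambda\neq0$. The form $m$ is positive definite on $V$. Indeed, its
kernel is $\ad\fh$-invariant, so complexifies to a sum of root spaces.
The root system has no component $A_1$, so for every root $\alpha$ there
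is a root $\beta$ such that $\alpha+\beta$ is a root.

Define a symmetric operator on $V$ by $E=-\theta/(8|\lambda|^2)$ on
$\fs_\lambda+\fs_{-\lambda}$. It commutes with $\ad\ft$. Since $\theta$
anticommutes with $\ad\fd$,
\begin{equation}\label{eq:cancel}
 \sum_{H_b\in\fd}[\ad H_b,[\ad H_b,E]]=-\tfrac12\theta\quad\text{on }V.
\end{equation}
For each restricted root choose $0\neq\phi_\lambda\in\fd^*$ orthogonal to
$\lambda$. Choose also $u_\lambda\in\fs_\lambda$ with a nonzero component
in every $\ft$-isotypic summand. Define $\sigma\colon\fh\to V$ by
$\sigma(\ft)=0$ and $\sigma(H)=\sum_\lambda\phi_\lambda(H)u_\lambda$ for
$H\in\fd$. Since $\ft$ acts faithfully on $V$,
\begin{equation}\label{eq:sigma}
 \sum_b[H_b,\sigma H_b]=0,\qquad
 n(T):=\sum_b|[T,\sigma H_b]|_Q^2>0\quad(0\neq T\in\ft).
\end{equation}

For $0<\eta<1$ and large $r$, put $\Xi H=rH+\eta r^{-1}\sigma H$ on $\fh$
and $\Xi=e^{-E/r^2}$ on $V$. We use the metric $Q$ and the bracket
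$\nu=\Xi^{-1}[\Xi\,\cdot,\Xi\,\cdot]$. For $H,H'\in\fh$ and $v,w\in V$,
\begin{align*}
 \nu(H,v)&=r[H,v]+r^{-1}\bigl([E,\ad H]v+\eta[\sigma H,v]_V\bigr)+O(r^{-2}),\\
 \nu(v,w)&=[v,w]_V+r^{-1}[v,w]_\fh+O(r^{-2}),\\
 \nu(H,H')&=\eta\bigl([H,\sigma H']-[H',\sigma H]\bigr)+O(r^{-2}).
\end{align*}
The polarization of the first sum in \eqref{eq:ric} is thus $O(r^{-1})$
whenever one argument lies in $\fh$. For $H\in\fd$, $T\in\ft$ and
$v\in V$, the symmetric parts have $\fh\to\fh$ blocks $O(r^{-2})$, and
their other blocks are as follows.
\[
\begin{array}{c|c|c}
 &V\to V&\fh\to V\\ \hline
 \Sop(\ad_\nu H)&r\ad H+O(r^{-1})&O(\eta)+O(r^{-2})\\
 \Sop(\ad_\nu T)&O(r^{-2})&\frac\eta2[T,\sigma(\cdot)]+O(r^{-2})\\
 \Sop(\ad_\nu v)&\Sop([v,\cdot]_V)+O(r^{-2})&-\frac r2[\cdot,v]+O(r^{-1})
\end{array}
\]
Using $B(H,v)=0$ we obtain
\begin{gather*}
 \Ric(H,H)=-r^2Q(H,H)+O(1),\qquad\Ric(H,T)=O(1),\\
 \Ric(H,v)=O(\eta r)+O(1),\qquad
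 \Ric(T,T)=-\tfrac12\eta^2n(T)+O(r^{-1}),\\
 \Ric(T,v)=\tfrac12r\eta\,Q\Bigl(\Bigl[T,\sum_b[H_b,\sigma H_b]\Bigr],v\Bigr)
 +O(r^{-1})=O(r^{-1}),
\end{gather*}
where the last equality is \eqref{eq:sigma}.

Consider the block on $V$. If $\eta$ and $E$ are replaced by zero, the
metric is isometric to $Q_{1/r^2}$, and by Lemma~\ref{lem:cartan} this
block tends to $-\frac14m+\frac12\theta$. The terms of $\nu$ containing
$\eta$ change it by $O(\eta)$. Indeed, those of order $r^{-1}$ are
multiplied by terms of order at most $r$, and $\nu|_{\fh\times\fh}$
enters only through its square. By \eqref{eq:linearization}, the term
containing $E$ adds the left side of \eqref{eq:cancel} in the limit.
Hence $\Ric|_V=-\frac14m+O(\eta)+O(r^{-1})$.

As $r\to\infty$, the Ricci form at $r^{-1}H+T+v$ therefore tends to
\[
 -Q(H,H)-\tfrac12\eta^2n(T)-\tfrac14m(v)+O(\eta)\bigl(|H|\,|v|+|v|^2\bigr).
\]
This is negative definite for small $\eta$. Fixing such an $\eta$ and
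then a large $r$ proves Theorem~\ref{thm:quasisplit}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
The quasi-split simple algebras of real rank one are $\slR$,
$\mathfrak{sl}(2,\CC)$ and $\mathfrak{su}(2,1)$. If $\fr=0$, use
Theorem~\ref{thm:quasisplit}, \eqref{eq:attach} and Milnor's result for
$\slR$. If $\fr\neq0$, the kernel of the action of $\fb$ on $\fn$ is an
ideal of $\fg$. By Theorem~\ref{thm:quasisplit} it has the form
$\fl\oplus\slR^{\oplus k}$, with $\fl$ zero or Ricci negative. Apply
Theorem~\ref{thm:radical} with $\fb_1$ the complementary ideal.
\end{proof}

\section{Further questions}

These results do not classify all Ricci negative Lie algebras.
Theorem~\ref{thm:ideal} determines the simple algebras that can occur as
ideals, but its construction chooses the complementary summand. We have
not decided which simple algebras with $\dim\fk<3\dim\fp$ are themselves
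Ricci negative, apart from the quasi-split ones of higher real rank and
$\slR$. In particular, $\mathfrak{sl}(2,\CC)$, $\mathfrak{su}(2,1)$ and
$\mathfrak{so}(n,1)$ for $4\leq n\leq6$ remain open.

In case~2 of Theorem~\ref{thm:radical}, the quasi-split hypothesis allows
the large deformation $q_t$ to be an automorphism of the limiting
nilpotent algebra. We do not know whether an admissible direction
suffices for every faithful Levi action, for example a compact one.

\end{document}
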